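# Sharp exponents for Galois orbits of special points, and ℓ-torsion in class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Galois orbit of a special point of a Shimura variety is known to grow like some positive power of its discriminant. We prove such a bound for all Shimura varieties with an explicit exponent that is best possible in general. For $\mathcal A_g$ we also determine the exact exponent in the theorem of Ullmo and Yafaev. The main tool is a Ramsey-theoretic strengthening of the Ellenberg–Venkatesh lemma. It also gives $|\mathrm{Cl}(E)[\ell]|\ll D_E^{1/2-1/(2\ell)+\varepsilon}$ for number fields of any degree. The results for general Shimura varieties and for class groups use the recent zero-free half-plane for Dedekind zeta functions. Those for abelian varieties do not.

## 1. Introduction

For an order $R$ in an étale $\mathbb Q$-algebra $E$ of degree $n$, put $D_R=|\mathrm{Disc}\,R|$ and $\mathrm{rd}(R)=D_R^{1/n}$. For the maximal order we write $D_E$ and $\mathrm{rd}(E)$.

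Let $x=[h,y]$ be a special point of $\mathrm{Sh}_K(G,X)$. We use the following notation.

- $\deg x$ is the size of the Galois orbit of $x$ over the reflex field of $(G,X)$.
- $T$ is the Mumford–Tate torus of $h$, and $d=\dim T$.
- $L\subset\mathbb C$ is the splitting field of $T$, and $f_T$ is the Artin conductor of $X^*(T)_{\mathbb Q}$.
- $K_T^m$ is the maximal compact subgroup of $T(\mathbb A_f)$, and $\mathrm{Cl}(T)=T(\mathbb Q)\backslash T(\mathbb A_f)/K_T^m$.
- $U\subset \mathrm{Cl}(T)$ is the image of the reciprocity map $r:\mathbb A_{L,f}^\times\to T(\mathbb A_f)$.

### Known results

Fix a Shimura variety with $K=\prod K_p$ and $G$ adjoint or equal to $\mathrm{GSp}_{2g}$. Let $x=[h,1]$ and $K_T=K\cap T(\mathbb A_f)$, and let $i(T)$ be the number of primes at which $K_T\ne K_T^m$. Ullmo and Yafaev [UY, Prop. 5.1] show that, for a constant $B>0$,
$$\deg x\gg B^{i(T)}[K_T^m:K_T]\,|U|.\tag{1}$$
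Their main theorem [UY, Thm. 6.1] states that, under GRH, there is an unspecified $\delta>0$ with
$$\deg x\gg B^{i(T)}[K_T^m:K_T]\,D_L^{\delta}.\tag{2}$$
They remove GRH when the reciprocity morphism has connected kernel. Tsimerman [T1] independently obtained comparable results, and proved $|\mathrm{Cl}(T)|=f_T^{1/2+o(1)}$.

Using the averaged Colmez formula [AGHM, YZ], Tsimerman [T2] then proved Edixhoven's conjecture: on $\mathcal A_g$ one has $\deg x\gg D_R^{\delta_g}$ for some $\delta_g>0$, where $R$ is the centre of the endomorphism ring. Binyamini–Schmidt–Yafaev [BSY] and Pila–Shankar–Tsimerman [PST] together proved a power lower bound for every Shimura variety. None of these general theorems specifies the exponent.

In 2026, following [O], Cureton–Thorner [CT] and Liu [Li] proved the following statement (Liu with a larger half-plane).

> **(Q)** No Dedekind zeta function vanishes in $\mathrm{Re}\,s>31/32$.

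This can replace GRH in the argument of [UY], but it does not improve that argument's exponent. Since [CT] and [Li] are preprints, I mark the results that use (Q). To my knowledge these results are new even under GRH.

### New results

Call a rational representation $V$ of $G$ *polarized* if $G$ preserves a bilinear form $\psi$ up to scalars and each $(V,h)$, $h\in X$, is a pure Hodge structure polarized by $\pm\psi$. Its *level* is $w=\max\{|a-b|:V^{a,b}\neq0\}$. The standard representation of $\mathrm{GSp}_{2g}$ has level 1. The adjoint representation of any nontrivial adjoint Shimura datum has level 2.

Fix a lattice $V_{\mathbb Z}$ with $K$-stable completion $\widehat V_{\mathbb Z}$. Let $R_x$ be the centre of the endomorphism ring of the integral Hodge structure $(V\cap y\widehat V_{\mathbb Z},h)$.

**Theorem 1** (uses (Q)). *Let $V$ be a faithful polarized representation of level $w\ge1$. Every special point satisfies*
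$$\deg x\ \ge\ c\cdot \mathrm{rd}(R_x)^{1/w-\varepsilon},$$
*where $c>0$ is effective and depends only on $\dim V$, $w$ and $\varepsilon$. For each $w$ there is a pair $(\mathrm{Sh}_K(G,X),V)$ for which $1/w$ cannot be increased.*

**Theorem 2.** *Let $A$ be an abelian variety of dimension $g$ over a number field $k$, with complex multiplication over $\bar k$. Let $R$ be the centre of $\mathrm{End}\,A_{\bar k}$. Then*
$$[k:\mathbb Q]\gg_{g,\varepsilon}\mathrm{rd}(R)^{1-\varepsilon},\qquad\text{and hence}\qquad [k:\mathbb Q]\gg_{g,\varepsilon}D_R^{1/(2g)-\varepsilon}.$$
*If $g$ is a power of $2$, the exponent $1/(2g)$ is optimal, even for simple $A$. For no $g$ can it be replaced by $1/g$.*

The next theorem concerns the inequality (2) itself.

**Theorem 3.**

(a) (uses (Q)) *If $G$ is adjoint and nontrivial, then $|U|\gg_{d,\varepsilon}f_T^{1/(4d)-\varepsilon}$. Consequently (2) holds with $\delta=\frac1{2d[L:\mathbb Q]}-\varepsilon$.*

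(b) *On $\mathcal A_g$, the inequality (2) holds for every $\delta<1/(2^gg!)$ and fails for every $\delta>1/(2^gg!)$.*

**Theorem 4** (uses (Q)). *For every number field $E$ of degree $n\geq2$ and every integer $\ell\ge2$,*
$$|\mathrm{Cl}(E)[\ell]|\ll_{n,\ell,\varepsilon}D_E^{\frac12-\frac1{2\ell}+\varepsilon}.$$

The previous general exponent was $\frac12-\frac1{2\ell(n-1)}$. It is due to Ellenberg–Venkatesh [EV] under GRH, and to Frei–Sofos–Widmer [FSW] from a zero-free half-plane. For $\ell=2$, our exponent $1/4$ is also smaller than those of [BSTTTZ], which are $0.2784\ldots$ for $n=3,4$ and $\frac12-\frac1{2n}$ for $n\geq5$.

I do not prove the expected asymptotic $|U|=f_T^{1/2+o(1)}$, and I do not claim that Theorem 3(a) is sharp.

*A correction.* The arXiv version of [UY] states larger exponents in special cases, such as $\delta=1/5-\varepsilon$ for simple abelian varieties with $g=2,3$. Example 8.2 contradicts these values. The proof of Lemme 3.5 there uses $v_p(D_L)=e-1$ at a tame prime, whereas $v_p(D_L)=(e-1)[L:\mathbb Q]/e$. Lemma 4.1(a) below is the sharp replacement. The inequality (1) is unaffected.

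### Method

Small split primes were used to produce distinct ideal classes in [AD], [EV] and [UY]. A coincidence of classes gives a small generator $t$ of $E$ lying in a lattice $\mathfrak a^{-1}$. One then bounds the discriminant using powers of $t$. These powers lie only in $\mathfrak a^{-(n-1)}$, which costs a factor $n-1$ in the exponent.

We instead consider the *span* of the short vectors of $\mathfrak a^{-1}$, where $\mathfrak a$ is a product of many small primes. Ramsey's theorem shows that this span is one fixed proper subspace for a positive proportion of the products. A coincidence among those products forces $t$ to stabilize that subspace, which is impossible for a generator.

## 2. Separated families of ideals

**Lemma 2.1.** *Given $m,n\ge1$, there are $N_0$ and $c>0$ with the following property. Let $P$ be a finite set with $|P|\ge N_0$. Let $S\mapsto W(S)$ be an inclusion-preserving map from subsets of $P$ to nonzero subspaces of $\mathbb Q^n$. Then there are a subspace $W_0$ and a family $\mathcal F$ of at least $c|P|^m$ subsets of size less than $m+n$ such that each $S\in\mathcal F$ satisfies*
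$$W(S)=W(S\cup\{p\})=W_0\quad\text{for some }p\in P\setminus S.$$

*Proof.* Call $S$ *stable* if $W(S)=W(S\cup\{p\})$ for some $p\notin S$. A *good $j$-pair* is an ordered pair $(S,S')$ of disjoint stable $j$-element sets with $W(S)=W(S')$.

Apply Ramsey's theorem $n+1$ times to choose $N_0$ as follows. Every $N_0$-subset of $P$ contains a set $Q$ of size $2(m+n)$ such that, for each $j\in[m,m+n]$, the function $\dim W$ takes a single value $d_j$ on the $j$-subsets of $Q$.

Since $1\le d_m\le\dots\le d_{m+n}\le n$, we have $d_j=d_{j+1}$ for some $j<m+n$. For this $j$, adding an element of $Q$ to a $j$-subset of $Q$ does not change $W$. Any two $j$-subsets of $Q$ are linked by exchanges of single elements. So they are all stable and have the same $W$, and $Q$ contains a good $j$-pair.

Let $b_j$ be the number of good $j$-pairs in $P$. We have shown
$$\sum_{j=m}^{m+n-1}b_j\binom{|P|-2j}{N_0-2j}\ge\binom{|P|}{N_0}.$$
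Hence for some $j$,
$$b_j\ge\frac1n\binom{|P|}{2j}\Big/\binom{N_0}{2j}\ge\frac1n\Big(\frac{|P|}{N_0}\Big)^{2j}.$$
There are at most $|P|^j$ choices of $S'$. So one of them has at least $|P|^j/(nN_0^{2j})$ partners $S$. Let $\mathcal F$ be the set of these partners, and put $W_0=W(S')$. ∎

Let $R$ be an order in an étale $\mathbb Q$-algebra $E$ of degree $n\ge2$. Put $\|v\|=\max_{\phi:E\to\mathbb C}|\phi(v)|$. For invertible ideals, say that $\mathfrak a$ is *close* to $\mathfrak b$ if
$$\mathfrak a=t\mathfrak b\quad\text{for some }t\in E^\times\text{ with }\|t\|\le2|\mathrm N t|^{1/n}.$$
A family of ideals is *separated* if no member is close to another.

**Proposition 2.2.** *Let $(\mathfrak a_p)_{p\in P}$ be finitely many integral invertible ideals of $R$, each of norm at most $Z$, where $Z\geq1$. Put $\mathfrak a_S=\prod_{p\in S}\mathfrak a_p$. Let $m\ge1$ and assume:*

1. *if $S\ne S'$ and $\mathfrak a_S=t\mathfrak a_{S'}$, then $\mathbb Q[t]=E$;*
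2. *$n^{n/2}(2^nZ)^{m+n}<D_R^{1/2}$.*

*Then the ideals $\mathfrak a_S$ include a separated family of size $\gg_{m,n}|P|^m$.*

*Proof.* We may assume $|P|\ge N_0$. Define
$$\rho_S=\prod_{p\in S}2\,(Z/\mathrm N\mathfrak a_p)^{1/n},\qquad W(S)=\mathrm{span}_{\mathbb Q}\{v\in\mathfrak a_S^{-1}:\|v\|\le\rho_S\}.$$
Then $1\in W(S)$. If $S\subsetneq S'$, then $\mathfrak a_S^{-1}\subset\mathfrak a_{S'}^{-1}$ and $2\rho_S\le\rho_{S'}$. So Lemma 2.1 applies, and gives $\mathcal F$ and $W_0$.

We claim that $W_0\ne E$. Otherwise, for $S\in\mathcal F$ there are linearly independent $v_1,\dots,v_n\in\mathfrak a_S^{-1}$ with $\|v_i\|\le\rho_S$. Hadamard's inequality gives
$$\frac{D_R^{1/2}}{\mathrm N\mathfrak a_S}\le|\det(\phi(v_i))|\le n^{n/2}\rho_S^n=\frac{n^{n/2}(2^nZ)^{|S|}}{\mathrm N\mathfrak a_S},$$
contrary to assumption 2.

By the construction in Lemma 2.1, all members of $\mathcal F$ have the same size. Suppose that $S\ne S'$ lie in $\mathcal F$ and that $\mathfrak a_S=t\mathfrak a_{S'}$ with $\|t\|\le2|\mathrm Nt|^{1/n}$. Since $|S|=|S'|$,
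$$|\mathrm Nt|^{1/n}=(\mathrm N\mathfrak a_S/\mathrm N\mathfrak a_{S'})^{1/n}=\rho_{S'}/\rho_S.$$
If $v\in\mathfrak a_S^{-1}$ and $\|v\|\le\rho_S$, then $tv\in\mathfrak a_{S'}^{-1}$ and $\|tv\|\le2\rho_{S'}$. Thus $tv\in W(S'\cup\{p\})=W_0$ for a suitable $p\notin S'$.

These vectors $v$ span $W_0$, so $tW_0\subset W_0$. As $1\in W_0$, we get $\mathbb Q[t]\subset W_0\ne E$, contrary to assumption 1. ∎

The following standard lemma is our only use of (Q).

**Lemma 2.3.** *For each $N$ there is an effective $C$ such that, if $L/\mathbb Q$ is Galois of degree at most $N$ and $Y\ge(\log3D_L)^C$, then at least $Y/(4N\log Y)$ primes $p\le Y$ split completely in $L$.*

*Proof.* By (Q) and the expansion of $\zeta_L'/\zeta_L$ over nearby zeros [IK, Prop. 5.7], we have $\zeta_L'/\zeta_L(s)\ll_N\log(D_L(|s|+3))$ on $\mathrm{Re}\,s=63/64$. Move the integral of $-\frac{\zeta_L'}{\zeta_L}(s)\frac{Y^s}{s(s+1)}$ from $\mathrm{Re}\,s=2$ to this line. This gives
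$$\sum_{\mathrm N\mathfrak n\le Y}\Lambda(\mathfrak n)\Big(1-\frac{\mathrm N\mathfrak n}Y\Big)=\frac Y2+O_N(Y^{63/64}\log3D_L).$$
Ramified primes, primes of degree greater than one and proper prime powers contribute $O_N(Y^{1/2}\log Y+\log D_L)$. Each completely split $p$ contributes at most $N\log Y$. ∎

Now let $L\subset\mathbb C$ be a Galois number field splitting $E$, and put $\Sigma=\mathrm{Hom}(E,L)$. Call $\nu:\Sigma\to\mathbb Z_{\ge0}$ *primitive* if for all $\phi\ne\phi'$ some $\sigma\in\mathrm{Gal}(L/\mathbb Q)$ has $\nu(\sigma\phi)\ne\nu(\sigma\phi')$. Put $|\nu|=\sum_\phi\nu(\phi)$.

For each $p\nmid D_R$ that splits completely in $L$, choose a prime $\mathfrak P\mid p$ of $L$. It identifies $R\otimes\mathbb Z_p$ with $\mathbb Z_p^\Sigma$. Define
$$\mathfrak a_p=\prod_{\phi\in\Sigma}(R\cap\phi^{-1}\mathfrak P)^{\nu(\phi)}.\tag{3}$$
This is an invertible ideal of norm $p^{|\nu|}$.

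**Proposition 2.4.** *Suppose that $\nu$ is primitive, that $n,[L:\mathbb Q],|\nu|\le N$, and that $D_L\le D_R^N$. Then the products $\mathfrak a_S$ of the ideals (3) include a separated family of size*
$$\gg_{N,\varepsilon}D_R^{1/(2|\nu|)-\varepsilon}.$$
*The constant is effective.*

*Proof.* Suppose $\mathfrak a_S=t\mathfrak a_{S'}$ and $p$ belongs to exactly one of $S,S'$. Then $v_{\mathfrak P}(\phi(t))=\pm\nu(\phi)$ for all $\phi$, with a single sign. If $\phi(t)=\phi'(t)$, then $\sigma\phi(t)=\sigma\phi'(t)$ for all $\sigma$, and primitivity gives $\phi=\phi'$. Hence $\mathbb Q[t]=E$, which is assumption 1 of Proposition 2.2.

Fix $m$, and put
$$Z=D_R^{1/(2(m+n+1))},\qquad Y=Z^{1/|\nu|}.$$
We may assume that $D_R$ is large in terms of $m$ and $N$. Then assumption 2 holds.

Let $P$ be the set of primes $p\le Y$ that split completely in $L$ and do not divide $D_R$. Lemma 2.3 gives $|P|\gg Y/\log Y$. So Proposition 2.2 gives a separated family of size $\gg(Y/\log Y)^m$. Now take $m$ large in terms of $N$ and $\varepsilon$. ∎

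## 3. Proof of Theorem 4

Take $R=O_E$ and let $L$ be the Galois closure of $E$, so that $D_L\le D_E^{n!}$ (see Lemma 4.1(a)). Let $\nu$ equal $\ell$ at one embedding and $0$ elsewhere. It is primitive because the Galois action on $\Sigma$ is transitive. Proposition 2.4 gives a separated family of $\gg D_E^{1/(2\ell)-\varepsilon}$ ideals, all of them $\ell$-th powers.

We finish as in [EV]. Put
$$\lambda(t)=\big(\log|\phi(t)|-\tfrac1n\log|\mathrm Nt|\big)_\phi,$$
and let $\mathfrak h$ be the real span of $\lambda(E^\times)$. The lattice $\lambda(O_E^\times)\subset\mathfrak h$ has covolume $\asymp_n\mathrm{Reg}_E$. By Northcott's theorem, its nonzero vectors have length $\gg_n1$.

Write the members of our family in a given ideal class as $t_i\mathfrak b$. By separation, the points $\lambda(t_i)$ are at mutual sup-distance more than $\log2$ in $\mathfrak h/\lambda(O_E^\times)$. So there are $O_n(\mathrm{Reg}_E)$ of them. Therefore
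$$|\ell\,\mathrm{Cl}(E)|\cdot\mathrm{Reg}_E\gg D_E^{1/(2\ell)-\varepsilon}.$$
Since $|\mathrm{Cl}(E)[\ell]|=h_E/|\ell\,\mathrm{Cl}(E)|$ and $h_E\mathrm{Reg}_E\ll D_E^{1/2+\varepsilon}$, the theorem follows. ∎

## 4. Two conductor inequalities

Let $\Gamma=\mathrm{Gal}(L/\mathbb Q)$. For a finite $\Gamma$-set $O$, let $E_O$ be the étale algebra with $\mathrm{Hom}(E_O,L)=O$. Then $D_{E_O}$ is the Artin conductor of $\mathbb Q[O]$.

**Lemma 4.1.** *Let $M$ be a faithful rational representation of $\Gamma$, of dimension $d\geq1$ and Artin conductor $f(M)$.*

(a) *We have $f(M)\ge\mathrm{rd}(L)^2$.*

(b) *Every finite $\Gamma$-stable spanning set $\Delta\subset M$ contains an orbit $O$ with $\mathrm{rd}(E_O)\ge f(M)^{1/(2d)}$.*

*Proof.* By the definition of the conductor through ramification groups, there are numbers $c_I\ge0$, indexed by the nontrivial subgroups $I\subset\Gamma$, such that
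$$\log f(M')=\sum_Ic_I\,\mathrm{codim}\,M'^I$$
for every representation $M'$.

(a) The regular representation gives $\log\mathrm{rd}(L)=\sum_I c_I(1-1/|I|)$. By faithfulness, $\mathrm{codim}\,M^I\ge1$. If equality holds, then $I$ acts faithfully on a rational line, so $|I|=2$. In all cases, therefore, $\mathrm{codim}\,M^I\ge2(1-1/|I|)$.

(b) Give $M_{\mathbb R}$ the inner product dual to the quadratic form $\xi\mapsto\sum_{\alpha\in\Delta}\xi(\alpha)^2$. It is $\Gamma$-invariant, and $\sum_{\alpha\in\Delta}|\pi\alpha|^2=\mathrm{rank}\,\pi$ for every orthogonal projection $\pi$.

Let $l_O$ be the value of $|\alpha|^2$ on the orbit $O$. Then $\sum_O|O|l_O=d$. Taking $\pi$ with kernel $M^I$ gives
$$\mathrm{codim}\,M^I\le\sum_Ol_O\,|O\setminus O^I|\le2\sum_Ol_O\,\mathrm{codim}\,\mathbb Q[O]^I.$$
Multiply by $c_I$ and sum to get
$$\log f(M)\le2\sum_O|O|l_O\log\mathrm{rd}(E_O)\le2d\max_O\log\mathrm{rd}(E_O).\qquad∎$$

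## 5. Special points

Let $\mu$ be the Hodge cocharacter of $h$. By the definition of canonical models [Mi, §12], the orbit of $[h,y]$ under $\mathrm{Gal}(\bar{\mathbb Q}/L)$ consists of the points $[h,r(s)y]$ with $s\in\mathbb A_{L,f}^\times$.

Let $p$ split completely in $L$, and let $\mathfrak P\mid p$ be the chosen prime. The idele equal to $p$ at $\mathfrak P$ and to $1$ elsewhere has image
$$a_p=\mu(p)\in T(L_{\mathfrak P})=T(\mathbb Q_p)$$
under $r$. Put $a_S=\prod_{p\in S}a_p$.

Since $T$ is the Mumford–Tate group, the Galois conjugates of $\mu$ span $X_*(T)_{\mathbb Q}$. In particular they separate the characters of $T$. This makes the functions $\nu$ used below primitive.

### The lower bound in Theorem 1

Replace $K$ by its subgroup acting trivially on $V_{\mathbb Z}/3V_{\mathbb Z}$. This leaves $R_x$ unchanged and multiplies $\deg x$ by at most $|\mathrm{GL}_{\dim V}(\mathbb F_3)|$.

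Let $\Lambda=V\cap y\widehat V_{\mathbb Z}$, and let $\mathcal O$ be its ring of Hodge endomorphisms. Put $R=R_x$, $E=R\otimes\mathbb Q$ and $n=\dim E$.

The algebra $\mathcal O_{\mathbb Q}$ is the commutant of $T$. So its centre $E$ consists of the rational endomorphisms that are scalar on each weight space. Hence $T\subset\mathrm{Res}_{E/\mathbb Q}\mathbb G_m$, and $\Sigma$ is the set of weights of $T$ on $V$.

As $V$ is faithful, $\Gamma$ acts faithfully on $\Sigma$. So $[L:\mathbb Q]\le n!$, and Lemma 4.1(a) gives $D_L\le D_R^{n!}$. Put
$$\nu(\phi)=\langle\phi,\mu\rangle-\min_{\phi'\in\Sigma}\langle\phi',\mu\rangle.$$
Hodge symmetry gives $\nu(\phi)+\nu(\bar\phi)=w$, so $|\nu|=nw/2$. By Proposition 2.4 there is a separated family of ideals $\mathfrak a_S$ of size
$$\gg D_R^{1/(nw)-\varepsilon/n}=\mathrm{rd}(R)^{1/w-\varepsilon}.$$
The fractional ideal $E\cap a_S\widehat R$ is a rational multiple of $\mathfrak a_S$. It remains to prove the following claim, a variant of [UY2, Lemma 2.2].

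**Claim.** *If $[h,a_Sy]=[h,a_{S'}y]$, then $\mathfrak a_S$ is close to $\mathfrak a_{S'}$.*

We have $a_S=\gamma a_{S'}\kappa$, where $\gamma\in G(\mathbb Q)$ centralizes $h$ and $\kappa\in yKy^{-1}$. Thus $\gamma\in\mathcal O_{\mathbb Q}^\times$ and $\kappa\in(\mathcal O\otimes\mathbb A_f)^\times$. Since $\kappa$ preserves $\widehat\Lambda$ and is trivial modulo 3, we have $\kappa^{\pm1}\in1+3\widehat{\mathcal O}$.

The elements $a_S$ and $a_{S'}$ are central in $\mathcal O\otimes\mathbb A_f$. So conjugation by $\gamma$ equals conjugation by $\kappa^{-1}$. It therefore preserves $\mathcal O$ and is trivial on $\mathcal O/3\mathcal O$.

Also, $\gamma$ is a similitude of the positive definite form $\pm\psi(u,h(i)v)$. So conjugation by $\gamma$ is an isometry of $\mathrm{End}(V_{\mathbb R})$, and it has finite order on the lattice $\mathcal O$. By Minkowski's lemma, a finite-order automorphism that is trivial modulo 3 is trivial. Hence $\gamma\in E^\times$, and then $\kappa\in\widehat R^\times$.

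It follows that $\mathfrak a_S=t\mathfrak a_{S'}$ with $t\in\mathbb Q^\times\gamma$. The eigenvalues of a similitude all have the same absolute value, so $\|t\|=|\mathrm Nt|^{1/n}$. This proves the claim and the lower bound. ∎

### Proof of Theorem 3(a)

Let $\Delta$ be the set of nonzero weights of $T$ on $\mathrm{Lie}\,G$. It spans $X^*(T)_{\mathbb Q}$ because $G$ is adjoint. By Lemma 4.1, some orbit $O\subset\Delta$ satisfies
$$\mathrm{rd}(E_O)\ge f_T^{1/(2d)}\ge\mathrm{rd}(L)^{1/d}.$$
The degree $[L:\mathbb Q]$ is bounded in terms of $d$. Hence $D_L\le D_{E_O}^N$ with $N=N(d)$.

The group $T(\mathbb R)$ is compact, so complex conjugation acts on $X^*(T)$ by $-1$, and $O=-O$. By the axioms for a Shimura datum, $\nu(\alpha)=1+\langle\alpha,\mu\rangle$ takes values in $\{0,1,2\}$. On $O$ it has $|\nu|=|O|$. Proposition 2.4, applied to the maximal order of $E_O$, gives a separated family of size $\gg\mathrm{rd}(E_O)^{1/2-\varepsilon}$.

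Consider the natural map $T\to\mathrm{Res}_{E_O/\mathbb Q}\mathbb G_m$. It sends $K_T^m$ to unit ideles, and $T(\mathbb Q)$ to elements whose conjugates all have absolute value 1. The ideal of the image of $a_S$ is a rational multiple of $\mathfrak a_S$.

So if $a_S$ and $a_{S'}$ agree in $\mathrm{Cl}(T)$, then $\mathfrak a_S$ is close to $\mathfrak a_{S'}$. Therefore $|U|\gg f_T^{1/(4d)-\varepsilon}$. The second assertion follows from Lemma 4.1(a) and (1). ∎

## 6. The lower bound in Theorem 2

Theorem 1 with $w=1$ gives this bound with an effective constant. Here is a proof that does not use (Q). It applies the period theorem directly, in the spirit of the endomorphism estimates of Masser–Wüstholz [MW], where [T2] passes through an isogeny theorem. We use two published results.

**Period theorem** ([GR, Thm. 1.2], keeping one archimedean place). Let $(A_1,\mathcal L)$ be a polarized abelian variety of dimension $e$ over a number field $k\subset\mathbb C$. Let $\omega$ be a period that is not a period of any proper abelian subvariety. Then
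$$(\deg_{\mathcal L}A_1)^{1/e}\le50e^{2e+6}\,[k:\mathbb Q]\,\|\omega\|_{\mathcal L}^2\,\max(1,h_F(A_1),\log\deg_{\mathcal L}A_1),$$
where $h_F$ is the stable Faltings height.

**Height bound** ([T2, Cor. 3.3]). A simple abelian variety of dimension $e$ with CM by $O_E$ has $h_F\le c(e,\varepsilon)D_E^\varepsilon$.

Replace $k$ by $k(A[3])$. This extension has bounded degree, and all endomorphisms of $A$ are defined over it [Si]. Then all abelian subvarieties of $A^{2g}$ are defined over $k$.

Put $E=R\otimes\mathbb Q$, of degree $n=2e\le2g$. Let $\omega\in H_1(A^{2g},\mathbb Z)$ have as its coordinates a basis of $H_1(A,\mathbb Z)$. The algebra $E$ is spanned by the rational points of the Mumford–Tate torus. So $E\omega$ is the smallest rational Hodge substructure containing $\omega$.

Let $A_1$ be the corresponding abelian subvariety. Its period lattice is $R\omega$. Thus $A_1(\mathbb C)=E_{\mathbb R}/R$, with complex structure given by a CM type $\Phi$, and the period $1$ lies in no proper abelian subvariety.

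The variety $A_0=E_{\mathbb R}/O_E$ is a product of simple abelian varieties with CM by maximal orders. The height bound and Faltings' isogeny inequality give
$$h_F(A_1)\le h_F(A_0)+\tfrac12\log[O_E:R]\le c(g,\varepsilon) D_R^\varepsilon.$$

By Minkowski's second theorem, $O_E$ has covering radius $O_g(D_E^{1/2})$. So for some $M\ll_gD_E^{1/2}$ we can find $\xi=\eta-\bar\eta$, with $\eta\in O_E$, such that
$$M\le\mathrm{Im}\,\phi(\xi)\le2M\quad\text{for all }\phi\in\Phi.$$
Up to sign, $\mathrm{Tr}(\xi u\bar v)$ is the Riemann form of a polarization $\mathcal L$ of $A_1$. This polarization is defined over $k$, since all endomorphisms of $A_1$ are. It satisfies
$$\|1\|_{\mathcal L}^2\asymp_gM,\qquad\deg_{\mathcal L}A_1=e!\,(|\mathrm N\xi|D_R)^{1/2}\asymp_gM^eD_R^{1/2}.$$
The period theorem now gives $M\,\mathrm{rd}(R)\ll[k:\mathbb Q]\,M\,D_R^\varepsilon$. Cancelling $M$ proves the bound. ∎

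## 7. The lower bound in Theorem 3(b)

By (1), it suffices to prove $|U|\gg D_L^{1/(2^gg!)-\varepsilon}$.

Keep the notation $E$, $e$, $\Phi$, $A_0$ of §6. The variety $A_0$ has Mumford–Tate group $T$, and $K_T^m$ preserves $\widehat O_E$. So $A_0$, with a polarization, has at most $[L:\mathbb Q]\,|U|$ Galois conjugates. Adding a level 3 structure gives a model over a field of degree $O_g(|U|)$. By Theorem 2 and Lemma 4.1(a),
$$|U|\gg D_E^{1/(2e)-\varepsilon}\gg D_L^{1/(e|\Gamma|)-\varepsilon}.$$
This suffices unless $e|\Gamma|>2^gg!$.

The group $\Gamma$ lies in $\mathcal C_e=\{\pm1\}^e\rtimes S_e$, the centralizer of complex conjugation $c$ among the permutations of $\Sigma$. So in the remaining case $e=g$ and $[\mathcal C_g:\Gamma]<g$. In that case we prove the stronger bound $|U|\gg\mathrm{rd}(L)D_L^{-\varepsilon}$.

**Step 1: $\Gamma$ contains all even sign changes.** Let $i_1$ be the index of the image of $\Gamma$ in $S_g$. Let $i_2$ be the index of $\Gamma\cap\{\pm1\}^g$ in $\{\pm1\}^g$. Then $i_1i_2<g$. In particular the image in $S_g$ is transitive, so $E$ is a CM field.

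Let $s_i$ be the $i$-th sign change, and write $i\sim j$ if $s_is_j\in\Gamma$. This is a $\Gamma$-invariant equivalence relation. Its classes have a common size $b$, and $b\ge2$ because $i_2<g$. If $b<g$, then $i_2\ge2$ and $i_1\ge\binom{g-1}{b-1}\ge g-1$, which is impossible. Hence $b=g$.

**Step 2: the image of $U$.** Let $H$ be the image of $U$ in $\mathrm{Cl}(E)$. Let $J\subset\mathrm{Cl}(E)$ be generated by the classes $[\mathfrak p\mathfrak q^{-1}]$, where $\mathfrak p,\mathfrak q$ lie over a common prime that splits completely in $L$. We claim that $(1-c)J\subset H$.

The group $H$ contains the classes of the products $\prod_{\phi\in\sigma\Phi}\phi^{-1}\mathfrak P$ for $\sigma\in\Gamma$. If $\mathfrak q\ne\mathfrak p,\bar{\mathfrak p}$, then one of these products involves both $\mathfrak p$ and $\bar{\mathfrak q}$. For $g\ge3$ this follows from Step 1, and for $g=2$ we have $\Gamma=\mathcal C_2$.

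Divide that product by the one obtained by changing those two signs. The result is $(1-c)[\mathfrak p\mathfrak q^{-1}]$. The case $\mathfrak q=\bar{\mathfrak p}$ follows by passing through a third prime.

**Step 3: $[\mathrm{Cl}(E):J]\ll D_L^\varepsilon$.** The group $\mathrm{Cl}(L)$ is generated by completely split primes. So the norm induces a map from the coinvariants $\mathrm{Cl}(L)_\Gamma$ to $\mathrm{Cl}(E)/J$. Its cokernel has order at most $[L:E]$.

The characters of $\mathrm{Cl}(L)_\Gamma$ are the $\Gamma$-invariant unramified characters of $\mathrm{Gal}(\bar{\mathbb Q}/L)$. By inflation–restriction, those in a subgroup of index at most $|H^2(\Gamma,\mathbb Q/\mathbb Z)|$ extend to $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$.

Such an extension is a Dirichlet character whose $p$-component has order dividing the ramification index $e_p$ of $L$. There are at most $\prod_{p\mid D_L}2e_p\ll D_L^\varepsilon$ of these.

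**Step 4: conclusion.** Let $F$ be the maximal real subfield of $E$. Chevalley's ambiguous class number formula bounds the kernel of $1-c$ on $\mathrm{Cl}(E)$ by $2^\tau h_F\ll h_FD_L^\varepsilon$, where $\tau$ is the number of places ramified in $E/F$. The regulators of $E$ and $F$ have bounded ratio. So Steps 2 and 3 and the Brauer–Siegel theorem give
$$|U|\ge|H|\gg\frac{h_E}{h_F}D_L^{-2\varepsilon}\gg(D_E/D_F)^{1/2}D_L^{-3\varepsilon}.$$
Finally, $D_E/D_F$ is the conductor of the faithful representation $\mathbb Q[\Sigma]^{c=-1}$. By Lemma 4.1(a) it is at least $\mathrm{rd}(L)^2$. ∎

## 8. Sharpness

**Example 8.1 (Theorem 1).** Let $G$ be the image of $\mathrm{GL}_2$ acting on $V=\mathrm{Sym}^w\mathbb Q^2$, and let $K$ be the stabilizer of $\mathrm{Sym}^w\widehat{\mathbb Z}^2$. For a prime $p>\max(w,2)$, let $x$ be the image of the elliptic curve $\mathbb C/\mathbb Z[\sqrt{-p}]$. Then $\deg x\ll p^{1/2+\varepsilon}$.

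Let $\theta$ be $\sqrt{-p}$ acting as a derivation on $\mathrm{Sym}^w\mathbb Z[\sqrt{-p}]$. Its eigenvalues are $(w-2i)\sqrt{-p}$ for $0\le i\le w$, and $R_x\otimes\mathbb Q=\mathbb Q[\theta]$.

Modulo $p$, $\theta$ is a single nilpotent Jordan block. So $1,\theta,\dots,\theta^w$ are independent modulo $p$, and $R_x\otimes\mathbb Z_p=\mathbb Z_p[\theta]$. Hence $v_p(D_{R_x})=w(w+1)/2$, and $\mathrm{rd}(R_x)^{1/w}\ge p^{1/2}$. The exponent $1/w$ is therefore optimal.

**Example 8.2 (Theorem 3(b)).** Fix a totally real field $F$ of degree $g$ with Galois group $S_g$. Let $p$ run over the odd primes that split completely in the narrow Hilbert class field of $F$. Choose a totally positive generator $\pi$ of a prime of $F$ above $p$, and put $E=F(\sqrt{-\pi})$.

Inertia at $p$ is generated by a single sign change, so $\Gamma=\mathcal C_g$ and every CM type of $E$ is primitive. All other ramified primes divide $2D_F$. Thus
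$$D_E\asymp p,\qquad D_L^{1/(2^gg!)}\asymp p^{1/2}.$$

On $\Lambda=\mathfrak d_F^{-1}\oplus O_F\sqrt{-\pi}$, where $\mathfrak d_F$ is the different, the alternating form $\mathrm{Tr}_{E/\mathbb Q}(\bar uv/(2\sqrt{-\pi}))$ is unimodular. For a suitable CM type $\Phi$ it is a principal polarization. This defines a point $x\in\mathcal A_g$.

The lattices $\Lambda$ and $O_E$ are commensurable with bounded indices. So $[K_T^m:K_T]$ and $i(T)$ are bounded. Since $f_T\le D_E$,
$$\deg x\ll|\mathrm{Cl}(T)|\ll f_T^{1/2+\varepsilon}\ll p^{1/2+\varepsilon}.$$
Hence (2) fails for every $\delta>1/(2^gg!)$.

**Example 8.3 (Theorem 2).** Take Example 8.2 with $[F:\mathbb Q]=s$, and let $(E^*,\Phi^*)$ be the reflex of $(E,\Phi)$. The embeddings of $E^*$ correspond to the $2^s$ CM types of $E$. A sign change fixes none of them, so $\mathrm{rd}(E^*)\ge p^{1/2}$.

An abelian variety $A$ of type $(O_{E^*},\Phi^*)$ is simple of dimension $g_0=2^{s-1}$, and its reflex field is $E$. By the first main theorem of complex multiplication [Sh, §15], the field of moduli of $A$ with a polarization lies in the Hilbert class field of $E$. So $A$ has a model over a field of degree
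$$\ll h_E\ll p^{1/2+\varepsilon},\qquad\text{whereas}\qquad D_{E^*}^{1/(2g_0)}\ge p^{1/2}.$$
This proves optimality in dimension $g_0$.

For general $g$, let $g_0$ be the largest power of 2 not exceeding $g$, and multiply $A$ by $g-g_0$ copies of a fixed CM elliptic curve. This shows that no exponent larger than $1/(2g_0)$ is possible, and $1/(2g_0)<1/g$. ∎

## References

[AD] F. Amoroso, R. Dvornicich, *Lower bounds for the height and size of the ideal class group in CM-fields*, Monatsh. Math. 138 (2003).

[AGHM] F. Andreatta, E. Goren, B. Howard, K. Madapusi Pera, *Faltings heights of abelian varieties with complex multiplication*, Ann. of Math. 187 (2018).

[BSTTTZ] M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman, Y. Zhao, *Bounds on 2-torsion in class groups of number fields and integral points on elliptic curves*, J. Amer. Math. Soc. 33 (2020).

[BSY] G. Binyamini, H. Schmidt, A. Yafaev, *Lower bounds for Galois orbits of special points on Shimura varieties: a point-counting approach*, arXiv:2104.05842.

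[CT] Cureton, Thorner, *Report: A quasi-Riemann hypothesis for Dedekind zeta functions*, Axiom Math preprint, hexagon:2610.00200v2 (2026).

[EV] J. Ellenberg, A. Venkatesh, *Reflection principles and bounds for class group torsion*, Int. Math. Res. Not. (2007).

[FSW] C. Frei, E. Sofos, M. Widmer, *Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields*, arXiv:2610.18491.

[GR] É. Gaudron, G. Rémond, *Théorème des périodes et degrés minimaux d'isogénies*, Comment. Math. Helv. 89 (2014); arXiv:1105.1230.

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.

[Li] B. Liu, *Zero-free half-planes for Hecke L-functions over number fields and Quasi-Riemann Hypothesis*, arXiv:2610.26835.

[Mi] J. S. Milne, *Introduction to Shimura varieties*, Clay Math. Proc. 4 (2005).

[MW] D. Masser, G. Wüstholz, *Endomorphism estimates for abelian varieties*, Math. Z. 215 (1994).

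[O] OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane Re s > 7/8*, preprint, September 2026.

[PST] J. Pila, A. N. Shankar, J. Tsimerman, *Canonical heights on Shimura varieties and the André–Oort conjecture*, with an appendix by H. Esnault and M. Groechenig, arXiv:2109.08788.

[Sh] G. Shimura, *Abelian Varieties with Complex Multiplication and Modular Functions*, Princeton, 1998.

[Si] A. Silverberg, *Fields of definition for homomorphisms of abelian varieties*, J. Pure Appl. Algebra 77 (1992).

[T1] J. Tsimerman, *Brauer–Siegel for arithmetic tori and lower bounds for Galois orbits of special points*, J. Amer. Math. Soc. 25 (2012).

[T2] J. Tsimerman, *The André–Oort conjecture for $\mathcal A_g$*, Ann. of Math. 187 (2018).

[UY] E. Ullmo, A. Yafaev, *Nombre de classes des tores de multiplication complexe et bornes inférieures pour les orbites galoisiennes de points spéciaux*, Bull. Soc. Math. France 143 (2015). Numbering follows the arXiv version of September 2012.

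[UY2] E. Ullmo, A. Yafaev, *Galois orbits and equidistribution of special subvarieties: towards the André–Oort conjecture*, Ann. of Math. 180 (2014).

[YZ] X. Yuan, S.-W. Zhang, *On the averaged Colmez conjecture*, Ann. of Math. 187 (2018).
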